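# On efficient inference for modularity in networks of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Distribution theory for modularity statistics and for the likelihood in stochastic blockmodels has relied on perfect recovery of the communities, which requires degrees that grow with the network. This paper treats bounded expected degrees, where every method misclassifies a positive fraction of the nodes. For any number of blocks and almost all parameters, we prove that the likelihood of the observed graph is locally asymptotically normal and that the maximum likelihood estimator is asymptotically normal and efficient. In the planted partition model, the same holds down to the information-theoretic threshold for weak recovery. Efficient confidence intervals and two-sample tests for modularity follow. The main step is a central limit theorem under the posterior law of the communities, which needs no assumption of correlation decay.

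## 1 Introduction

Modularity (Newman and Girvan, 2004) is a standard numerical summary of community structure. Comparing its value across networks requires a standard error. Mitra, Prasad and Cape (2024) provide one for three modularity statistics in stochastic blockmodels. Their statistics are defined through the true partition, and they become usable when an estimated partition equals the true one. This needs expected degrees of at least logarithmic order.

The same restriction appears in the likelihood theory on which they build. Bickel, Choi, Chang and Zhang (2013) prove asymptotic normality of the maximum likelihood estimator when the degree grows faster than $\log n$, by showing that the graph is then as informative as the graph together with its labels. Consistency of modularity maximization also requires growing degrees (Bickel and Chen, 2009; Bhamidi et al., 2026).

Much less is known for bounded degrees. The maximal modularity is then bounded away from zero even without communities (McDiarmid and Skerman, 2020). Subgraph counts give moment estimators under identifiability conditions (Bickel, Chen and Levina, 2011), and cycle counts give a consistent estimator for two symmetric blocks above the Kesten–Stigum threshold (Mossel, Neeman and Sly, 2015). Decelle et al. (2011) study likelihood maximization by non-rigorous methods. To our knowledge, no limit law for the maximum likelihood estimator and no sharp efficiency bound has been established in this regime.

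This paper establishes both. The theory covers the general blockmodel at all bounded densities. It also covers the planted partition model throughout the region where the communities are weakly recoverable, including the part where recovery is believed to be computationally hard. Proofs are given in the appendix.

## 2 Background

### 2.1 Random graph models

**Definition 2.1 (Bounded-degree blockmodel).** Fix $K\ge2$. Let $\vartheta=(\pi,B)$, where $\pi$ is a positive probability vector and $B$ is a symmetric $K\times K$ matrix with positive entries. Under $\mathbb P_\vartheta$, the labels $\tau_1,\dots,\tau_n$ are i.i.d. with law $\pi$. Given $\tau$, the entries $A_{ij}=A_{ji}$, $i<j$, are independent Bernoulli$(B_{\tau_i\tau_j}/n)$, and $A_{ii}=0$. Only $A$ is observed.

We consider two models, each with an open set $\Omega$ of parameters.

**The general model.** Here $\pi$ and $B$ are unrestricted. The set $\Omega$ consists of the parameters for which $B$ is invertible and the expected degrees $(B\pi)_k$ are distinct. Its complement has Lebesgue measure zero.

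**The planted partition model.** Here $\pi$ is uniform, $B_{kk}=a$, and $B_{kl}=b$ for $k\ne l$. The parameter is $(a,b)$. For $x\in\{0,1\}^n$, put
$$\beta(x)_k=n^{-1}\sum_i x_i\big(\mathbb I\{\tau_i=k\}-1/K\big).$$
*Weak recovery* is possible if some estimator $x(A)$ and some $c>0$ satisfy $\liminf_n\mathbb P(\|\beta(x(A))\|\ge c)>0$. The set $\Omega$ is the interior of the set of such parameters.

In the second model, $\Omega$ contains the Kesten–Stigum region $(a-b)^2>K(a+(K-1)b)$ (Massoulié, 2014; Mossel, Neeman and Sly, 2018; Abbe and Sandon, 2018), and it equals that region when $K=2$. Below the weak recovery threshold, no test consistently distinguishes the model from an Erdős–Rényi graph (Mossel, Neeman and Sly, 2015; Mossel, Sly and Sohn, 2025). Consistent estimation is therefore impossible there.

### 2.2 Basics of network modularity

For a graph with degrees $d_i$ and $m$ edges, the normalized Newman–Girvan modularity of a labeling $\sigma$ is
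$$Q_{\rm NG}(\sigma;A)=\frac1{2m}\sum_{i,j}\Big(A_{ij}-\frac{d_id_j}{2m}\Big)\mathbb I\{\sigma_i=\sigma_j\}.$$
At the true labels it converges in probability to the population modularity
$$Q(\vartheta)=\sum_k\left\{\frac{\pi_k^2B_{kk}}{\pi^\top B\pi}-\Big(\frac{\pi_k(B\pi)_k}{\pi^\top B\pi}\Big)^2\right\}.$$
In the planted partition model, $Q=(1-1/K)(a-b)/(a+(K-1)b)$.

## 3 Modularity-based inference

### 3.1 Modularity variants

Let $\ell_n(\vartheta)=\log\sum_\sigma\mathbb P_\vartheta(\tau=\sigma,A)$ be the log-likelihood. Fix a compact set $\mathcal K$ of parameters of the model, invariant under relabeling of the blocks. It need not lie in $\Omega$. The true parameter is always taken in its interior. Let $\widehat\vartheta$ maximize $\ell_n$ over $\mathcal K$.

**Definition 3.1 (Oracle and maximum likelihood modularities).** Set
$$Q_{\rm O}=Q_{\rm NG}(\tau;A),\qquad Q_{\rm ML}=Q(\widehat\vartheta).$$

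The first is the modularity of the true partition, which cannot be computed from a bounded-degree graph. The second is observable.

### 3.2 Modularity asymptotics

#### 3.2.1 Notational setup

The blocks of $\widehat\vartheta$ are labeled so that it is closest to $\vartheta$. Let
$$\Delta_n=n^{-1/2}\nabla\ell_n(\vartheta),\qquad I_n=\operatorname{Cov}_\vartheta(\Delta_n),\qquad \widehat I=-n^{-1}\nabla^2\ell_n(\widehat\vartheta).$$
Let $S_n$ be the score of the complete data $(\tau,A)$ divided by $\sqrt n$, so that $\Delta_n=\mathbb E[S_n\mid A]$. Its limiting covariance $I_{\rm c}$ is given, for a direction $h=(p,G)$, by
$$h^\top I_{\rm c}h=\sum_k p_k^2/\pi_k+\tfrac12\sum_{k,l}\pi_k\pi_lG_{kl}^2/B_{kl}.$$
We write $X_n\approx\mathcal N(0,\Sigma_n)$ when the bounded Lipschitz distance between the two laws tends to zero.

A limit statement holds *for almost all $\vartheta$* if every subsequence of network sizes has a further subsequence along which it holds at Lebesgue-almost every $\vartheta\in\Omega$. This is convergence in measure: within any compact set, the parameters at which the error exceeds a fixed tolerance have volume tending to zero. In the planted partition model, volume means area in the $(a,b)$ plane.

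#### 3.2.2 Asymptotic distributions

All three theorems apply to both models.

**Theorem 3.1 (Rate of convergence).** For every $\vartheta\in\Omega$, $\widehat\vartheta-\vartheta=O_{\mathbb P}(n^{-1/2})$.

**Theorem 3.2 (Local asymptotic normality).** For almost all $\vartheta$, the following hold.

1. The conditional law of $S_n$ given $A$ approaches $\mathcal N(\Delta_n,I_{\rm c}-I_n)$ in probability, and $\Delta_n\approx\mathcal N(0,I_n)$.
2. The eigenvalues of $I_n$ stay bounded away from zero and infinity.
3. Uniformly for $h$ in compact sets, together with two derivatives in $h$,
$$\ell_n(\vartheta+h/\sqrt n)-\ell_n(\vartheta)=h^\top\Delta_n-\tfrac12h^\top I_nh+o_{\mathbb P}(1).$$

**Theorem 3.3 (Limiting distributions).** Write $q=\nabla Q(\vartheta)$. For almost all $\vartheta$, we have $\widehat I-I_n\to0$ in probability, and
$$\sqrt n(\widehat\vartheta-\vartheta)\approx\mathcal N(0,I_n^{-1}),$$
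$$\sqrt n\,(Q_{\rm ML}-Q(\vartheta))\approx\mathcal N(0,q^\top I_n^{-1}q),$$
$$\sqrt n\,(Q_{\rm ML}-Q_{\rm O})\approx\mathcal N\big(0,q^\top(I_n^{-1}-I_{\rm c}^{-1})q\big).$$
The estimators $\widehat\vartheta$ and $Q_{\rm ML}$ are efficient in the sense of the Hájek–Le Cam convolution theorem. Moreover, $2(\ell_n(\widehat\vartheta)-\ell_n(\vartheta))$ is asymptotically chi-squared, with degrees of freedom equal to the dimension of the model.

The third limit quantifies the cost of not knowing the communities. It also gives an interval for the modularity of the true partition, although that partition cannot be recovered.

### 3.3 Hypothesis testing

Put $\widehat{\rm se}^{\,2}=n^{-1}\nabla Q(\widehat\vartheta)^\top\widehat I^{-1}\nabla Q(\widehat\vartheta)$. Since $Q$ is a nonconstant rational function, $q\ne0$ almost everywhere. Hence $Q_{\rm ML}\pm z_{\alpha/2}\widehat{\rm se}$ has limiting coverage $1-\alpha$ for almost all $\vartheta$.

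A small randomization removes the exceptional parameters. For $s\in(0,1]$, form $A^s$ by treating the pairs independently: keep $A_{ij}$ with probability $s$, and otherwise replace it by a Bernoulli$(1/n)$ variable. Then $A^s$ is a blockmodel with parameter
$$\vartheta^s=\big(\pi,\ sB+(1-s)\mathbf 1\mathbf 1^\top\big).$$

**Corollary 3.4 (Validity at every parameter).** Suppose that $\vartheta^s\in\Omega$ for all $s\in[s_0,1]$, as holds for every $\vartheta\in\Omega$ when $s_0<1$ is close enough to one. Draw $s$ uniformly from $[s_0,1]$. Compute $Q_{\rm ML}$ and $\widehat{\rm se}$ from the likelihood of $A^s$, viewed as a function of the original parameter. If $q\ne0$, then
$$(Q_{\rm ML}-Q(\vartheta))/\widehat{\rm se}\ \xrightarrow{\rm d}\ \mathcal N(0,1).$$

For two independent networks satisfying these conditions, equality of the population modularities can be tested with
$$\big(Q_{\rm ML}^{(1)}-Q_{\rm ML}^{(2)}\big)\big/\big(\widehat{\rm se}_1^{\,2}+\widehat{\rm se}_2^{\,2}\big)^{1/2}.$$
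This statistic is asymptotically standard normal under the null hypothesis. The networks may differ in size, mean degree and number of blocks.

## 4 Discussion

Three questions remain open. First, we do not prove that $I_n$ converges, and the exceptional parameters in Theorems 3.2 and 3.3 may vary with $n$. Second, the results concern the exact likelihood and do not provide a fast algorithm for maximizing it. Third, the number of blocks is taken as known, and degree-corrected models are not treated.

The central limit theorem behind these results, Proposition A.2, uses little beyond the locality of the posterior and the randomness of neighborhoods. It may be useful for other latent variable models on sparse graphs.

## A Appendix: proofs

The proof of Theorem 3.2 has four steps.

1. The complete score is conditionally normal once $o(n)$ noisy labels are revealed (Section A.2).
2. Such labels can be simulated from held-out edges (Section A.3).
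3. They therefore carry no additional local information at most parameters (Section A.4).
4. The conditional covariance is asymptotically deterministic (Section A.5).

Constants $c,C$ may depend on the fixed parameters, but not on $n$.

### A.1 The complete likelihood

Fix a direction $h=(p,G)$. Set $g(k)=p_k/\pi_k-(G\pi)_k$ and $g(k,l)=G_{kl}/B_{kl}$. Linearizing the numbers of pairs of each type in the block sizes gives
$$h^\top S_n=n^{-1/2}\Big\{\sum_vg(\tau_v)+\sum_{uv\in E}g(\tau_u,\tau_v)\Big\}+\text{constant}+o_{L^2}(1),\tag{1}$$
where $E$ is the edge set. We drop the remainder from now on.

The block sizes are multinomial, and the edge counts are conditionally binomial. Hence $S_n$ is asymptotically $\mathcal N(0,I_{\rm c})$, and each of its exponential moments is bounded in $n$. By Taylor expansion, the complete-data likelihood ratio $\Lambda_n(h)$ of $\vartheta+h/\sqrt n$ against $\vartheta$ satisfies
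$$\Lambda_n(h)-\exp\big(h^\top S_n-\tfrac12h^\top I_{\rm c}h\big)\to0\quad\text{in }L^1.\tag{2}$$
This holds uniformly on compact sets, together with two derivatives. In particular, local alternatives are contiguous to $\mathbb P_\vartheta$.

Call $S_n$ *conditionally normal* given $\mathcal F_n$ if its conditional law approaches, in probability, the normal law with the same conditional mean and covariance.

**Lemma A.1.** Let $L_n(h)=\mathbb E[\Lambda_n(h)\mid\mathcal F_n]$. If $S_n$ is conditionally normal, then
$$\log L_n(h)=h^\top\mathbb E[S_n\mid\mathcal F_n]-\tfrac12h^\top\{I_{\rm c}-\operatorname{Cov}(S_n\mid\mathcal F_n)\}h+o_{\mathbb P}(1),\tag{3}$$
locally uniformly with two derivatives. Conversely, $S_n$ is conditionally normal if, on every finite set of rational $h$, $\log L_n$ is within $o_{\mathbb P}(1)$ of some random polynomial of degree at most two.

*Proof.* By the exponential moment bounds, the conditional laws form a tight sequence of random measures. Along convergent subsequences, their moments and Laplace transforms converge jointly with them, the latter locally uniformly with all derivatives. A law is normal exactly when its log-Laplace transform is quadratic on rational points. Apply (2). ∎

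### A.2 Conditional normality given a survey

Fix $\delta\in(0,1)$, and let $W(k,y)=(1-\delta)/K+\delta\,\mathbb I\{k=y\}$. Put $T_n=\lceil n^{39/40}\rceil$. A *survey* $Y$ consists of an independent uniform $T\in\{0,\dots,T_n-1\}$ and observations $(i_t,y_t)_{t\le T}$. The nodes $i_t$ are independent and uniform, and the $y_t$ are drawn independently from $W(\tau_{i_t},\cdot)$.

**Proposition A.2.** For every $\vartheta$ and $\delta$, $S_n$ is conditionally normal given $(A,Y)$.

The proof uses two bounds on posterior correlations. The first is a form of the pinning lemma (Montanari, 2008; Coja-Oghlan et al., 2018). The second is an estimate of the next order.

Write $\mathbb E_t$ and $\operatorname{Cov}_t$ for conditioning on the graph and the first $t$ observations. Write $\kappa_t$ for the conditional expectation of a product of three centered variables. Let $1_{iy}=\mathbb I\{\tau_i=y\}$, and let $\operatorname{av}$ denote a uniform average.

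**Lemma A.3.** Let $H$ and $\Psi$ be functions of the graph and its labels, with $H$ real, $\Psi$ valued in a Euclidean space, and $|H|,\|\Psi\|\le1$. Then, for $0<\lambda\le1$,
$$\mathbb E\operatorname{av}_i\sum_y\|\operatorname{Cov}_T(\Psi,1_{iy})\|^2\le C/T_n,\tag{4}$$
$$\mathbb E\Big[\mathbb I\{\|\operatorname{Cov}_T(\Psi)\|_{\rm op}\le\lambda^2\}\operatorname{av}_i\sum_y\|\kappa_T(H,\Psi,1_{iy})\|^2\Big]\le C\lambda/T_n.\tag{5}$$
The constant does not depend on the dimension. The same bounds hold when one node, its edges and the observations at that node are discarded.

*Proof.* If observation $t+1$ is $(i,y)$, Bayes' rule gives
$$\mathbb E_{t+1}\Psi-\mathbb E_t\Psi=\delta\operatorname{Cov}_t(\Psi,1_{iy})\big/\mathbb E_tW(\tau_i,y).\tag{6}$$
The denominator lies in $[(1-\delta)/K,1]$. The expected squared increments of this martingale sum to at most one, which proves (4).

Put $X_t=\operatorname{Cov}_t(H,\Psi)$. Then
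$$X_{t+1}=X_t+\xi_t-(\mathbb E_{t+1}H-\mathbb E_tH)(\mathbb E_{t+1}\Psi-\mathbb E_t\Psi),$$
where $\xi_t$ is the martingale increment (6) for $(H-\mathbb E_tH)(\Psi-\mathbb E_t\Psi)$. Thus
$$\mathbb E_t\|\xi_t\|^2\ge c\operatorname{av}_i\sum_y\|\kappa_t(H,\Psi,1_{iy})\|^2.$$
By Cauchy–Schwarz, the expected norms of the product terms sum to at most one.

The function $F(x)=(\lambda^2+\|x\|^2)^{1/2}$ is convex and 1-Lipschitz. Its Hessian is at least $c/\lambda$ on $\|x\|\le C\lambda$. When $\|\operatorname{Cov}_t(\Psi)\|_{\rm op}\le\lambda^2$, both $\|X_t\|$ and $\|\xi_t\|$ are at most $C\lambda$, so
$$\mathbb E_tF(X_t+\xi_t)-F(X_t)\ge (c/\lambda)\,\mathbb E_t\|\xi_t\|^2.$$
Otherwise the left side is still nonnegative. Since $F(X_t)\le2$, summing over $t$ proves (5). The argument is unchanged after discarding a node. ∎

*Proof of Proposition A.2.* It suffices to treat a scalar statistic $S$ of the form (1). Let $\mu$ be the posterior given $(A,Y)$, and let $\sigma$ denote a labeling drawn from it. Put $Z_k=n^{-1/2}(\#\{v:\sigma_v=k\}-n\pi_k)$. Write $\partial v$ for the neighbors of $v$. In this proof, $\lesssim$ and $\widetilde O$ hide deterministic factors $n^{o(1)}$, and $\lambda=n^{-1/10}$.

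*Step 1: a good event.* Let $\Psi_j(\sigma)=(\mathbb I\{\sigma_U=x\})_{U,x}$, indexed by $j$-tuples $U$ of nodes and $x\in[K]^j$, with inner product $\operatorname{av}_U\sum_x$. It has norm one. For a law $\nu$, put $\gamma_j(\nu)^2=\|\operatorname{Cov}_\nu(\Psi_j)\|_{\rm op}$.

If $R$ is the fraction of agreements between two independent samples from $\nu$, the inner product of their vectors $\Psi_j$ is $R^j$. The squared Hilbert–Schmidt norm of the covariance is the second moment of the doubly centered version of this kernel. Hence
$$\gamma_j^4\le\operatorname{Var}(R^j)\le j^2\operatorname{Var}(R)\le2j^2\gamma_1^2,\tag{7}$$
where the last step is the Efron–Stein inequality.

There is $D=o(\log n)$ such that the following event $\mathcal G$ has probability tending to one.

* For each $v$, fewer than $D$ edges and observations involve $\{v\}\cup\partial v$.
* $\mu(|S|+\|Z\|>\log n)\le n^{-10}$.
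* $\gamma_1(\mu)\le n^{-0.22}$.

The first two properties follow from bounded exponential moments of every order. The third follows from (4), which gives $\mathbb E\gamma_1(\mu)^4\le C/T_n$. We work on $\mathcal G$.

Fix $v$, and let $\nu$ be the posterior after discarding $v$, its edges and its observations. Then
$$\mu(\sigma)\ \propto\ \nu(\sigma_{-v})\,w_v(\sigma_v)\prod_{u\in\partial v}\frac{B_{\sigma_u\sigma_v}}{1-B_{\sigma_u\sigma_v}/n}\ \cdot\ \zeta(\sigma),\tag{8}$$
where $w_v$ contains the prior and the observations at $v$, and
$$\zeta=\prod_{u\ne v}(1-B_{\sigma_u\sigma_v}/n)=\exp\{-(B\pi)_{\sigma_v}-n^{-1/2}(BZ)_{\sigma_v}+O(1/n)\}.$$
Thus $\nu$ and the corresponding marginal of $\mu$ are comparable within a factor $C^D=n^{o(1)}$. By (7),
$$\gamma_j(\nu)\le\lambda\qquad(j\le D).\tag{9}$$
Changing the labels on $\partial v$ changes a weight by at most $C^D$. Therefore every labeling of $\partial v$ has $\nu$-probability at least $n^{-o(1)}$.

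*Step 2: the neighbors act additively.* Let $\varphi$ be a function bounded by $2\log n$, with first and second derivatives bounded by a constant. Write $S=S'+n^{-1/2}g_v$, where
$$g_v=g(\sigma_v)+\sum_{u\in\partial v}g(\sigma_u,\sigma_v).$$
Let $Z'$ be $Z$ with node $v$ omitted and each coordinate clipped to $[-2\log n,2\log n]$. Let $H$ range over $\varphi(S')$, $\varphi'(S')$, and the coordinates of $Z'$ and $Z'\varphi(S')$. We will use two choices of $\varphi$, and include both in this list.

For a tuple $U$, let $\nu_U$ be the marginal of $\nu$, and set
$$r_U(x)=\operatorname{Cov}_\nu(H,\mathbb I\{\sigma_U=x\}),\qquad\eta_U=\Big\|\nu_U-\bigotimes_{u\in U}\nu_u\Big\|.$$
Let $\kappa_{U,i}$ be the array of third cumulants of $H$, $\mathbb I\{\sigma_U=x\}$ and $\mathbb I\{\sigma_i=y\}$. Expanding the centered product gives the exact identity
$$r_{(U,i)}=r_U\otimes\nu_i+\nu_U\otimes r_i+\kappa_{U,i}.\tag{10}$$
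List $\partial v$ in random order as $u_1,u_2,\dots$, and define
$$\omega_v=n^{-1/2}+\sum_H\sum_{u\in\partial v}\|r_u\|,$$
$$e_v=(\eta_{\partial v}+n^{-1/2})\,\omega_v+\sum_H\sum_{j\ge2}\|\kappa_{(u_1,\dots,u_{j-1}),u_j}\|.$$
Iterate (10) and divide by $\nu_{\partial v}$. This gives
$$\mathbb E_\nu[H\mid\sigma_{\partial v}]=\mathbb E_\nu H+\sum_{u\in\partial v}\frac{r_u(\sigma_u)}{\nu_u(\sigma_u)}+\widetilde O(e_v),\tag{11}$$
and the sum is $\widetilde O(\omega_v)$.

We claim that
$$\mathbb E[\mathbb I_{\mathcal G}\,\omega_v^2]\lesssim1/T_n,\qquad\mathbb E[\mathbb I_{\mathcal G}\,e_v^2]\lesssim\lambda/T_n.\tag{12}$$
Given $\tau$ and the data defining $\nu$, a specified set of $j$ nodes equals $\partial v$ with probability at most $(C/n)^j$. Expectations over the neighbors are therefore bounded by $\sum_{j\le D}C^j/j!$ times averages over independent uniform $j$-tuples. We may replace $\mathcal G$ by the event (9), which depends only on $\nu$.

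Now (4) bounds the terms $\|r_u\|^2$, and (5) bounds the cumulants. By (9), for every fixed $i$,
$$\operatorname{av}_U\|\nu_{(U,i)}-\nu_U\otimes\nu_i\|^2\le\lambda^2.$$
Removing coordinates one at a time shows that, with any one coordinate $u$ held fixed, the average of $\eta_U^2$ over the others is $\widetilde O(\lambda^2)$. The terms $\eta_{\partial v}^2\omega_v^2$ thus contribute $\widetilde O(\lambda^2/T_n)$. This proves (12).

*Step 3: conditional expectations on stars and edges.* Let $\Phi=\varphi(S)$, and put
$$\Phi_v=\mathbb E_\mu[\Phi\mid\sigma_v,\sigma_{\partial v}],\qquad\Phi_{uv}=\mathbb E_\mu[\Phi\mid\sigma_u,\sigma_v].$$
Expanding $\varphi$ and $\zeta$ to first order in (8) gives
$$\begin{aligned}\Phi_v={}&\mathbb E_\nu[\varphi(S')\mid\sigma_{\partial v}]+n^{-1/2}g_v\,\mathbb E_\nu[\varphi'(S')\mid\sigma_{\partial v}]\\&-n^{-1/2}\big(B\operatorname{Cov}_\nu(Z',\varphi(S')\mid\sigma_{\partial v})\big)_{\sigma_v}+\widetilde O(1/n).\end{aligned}$$
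By (11), each $\mathbb E_\nu[H\mid\sigma_{\partial v}]$ is within $\widetilde O(\omega_v+e_v)$ of $\mathbb E_\nu H$. The same is true of $\mathbb E_\mu H$, because by (8) it is a mixture of these conditional expectations up to $\widetilde O(n^{-1/2})$.

Set $\theta_\Phi=\mathbb E_\mu\varphi'(S)$ and $z_\Phi=\operatorname{Cov}_\mu(Z,\Phi)$. Neither depends on $v$. We obtain
$$\Phi_v=\text{constant}+n^{-1/2}\{\theta_\Phi g_v-(Bz_\Phi)_{\sigma_v}\}+\sum_{u\in\partial v}\alpha_{u\to v}(\sigma_u)+\widetilde O(e_v),\tag{13}$$
where $\alpha_{u\to v}=r_u/\nu_u$ for $H=\varphi(S')$. In particular, the oscillation of $\Phi_v$ is $\widetilde O(\omega_v+e_v)$.

By (8), the $\mu$-law of $(\sigma_v,\sigma_{\partial v})$ is within $\widetilde O(\eta_{\partial v}+n^{-1/2})$ of a law under which the neighbors are independent given $\sigma_v$. Taking a further conditional expectation in (13) gives, for $u\in\partial v$,
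$$\Phi_{uv}=n^{-1/2}\theta_\Phi g(\sigma_u,\sigma_v)+\alpha_{u\to v}(\sigma_u)+(\text{a function of }\sigma_v)+\widetilde O(e_v).$$
The same holds with $u$ and $v$ exchanged. A function of two labels that is uniformly close to a function of either label alone is close to a constant. Hence
$$\Phi_{uv}=\text{constant}+n^{-1/2}\theta_\Phi g(\sigma_u,\sigma_v)+\alpha_{u\to v}(\sigma_u)+\alpha_{v\to u}(\sigma_v)+\widetilde O(e_u+e_v).\tag{14}$$

*Step 4: a symmetric form.* Let $\Xi=\psi(S)$ be the second test function. Consider
$$\mathcal B(\Phi,\Xi)=\sum_v\operatorname{Cov}_\mu(\Phi_v,\Xi_v)-\sum_{uv\in E}\operatorname{Cov}_\mu(\Phi_{uv},\Xi_{uv}).$$
This form is modeled on linear response in the Bethe approximation (compare Welling and Teh, 2004). It equals $\operatorname{Cov}_\mu(\sum_v\Phi_v-\sum_{uv}\Phi_{uv},\Xi)$.

Substitute (13) and (14). Every $\alpha_{u\to v}$ cancels. Each remainder depends only on a star or an edge, so in its covariance with $\Xi$ we may replace $\Xi$ by $\Xi_v$ or $\Xi_{uv}$. The oscillation of $\Xi_{uv}$ is at most that of either $\Xi_u$ or $\Xi_v$. Therefore
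$$\mathcal B(\Phi,\Xi)=\theta_\Phi\operatorname{Cov}_\mu(S,\Xi)-z_\Phi^\top Bz_\Xi+\widetilde O\Big(\sum_ve_v(\omega_v+e_v)\Big).$$
By (12), the remainder has expectation $\widetilde O(n\lambda^{1/2}/T_n)=\widetilde O(n^{-1/40})$ on $\mathcal G$. Both $\mathcal B$ and $B$ are symmetric, so
$$\theta_\Phi\operatorname{Cov}_\mu(S,\Xi)=\theta_\Xi\operatorname{Cov}_\mu(S,\Phi)+o_{\mathbb P}(1).$$
Choose $\psi$ equal to the identity on $[-\log n,\log n]$. This yields Stein's identity,
$$\operatorname{Cov}_\mu(S,\varphi(S))=\operatorname{Var}_\mu(S)\,\mathbb E_\mu\varphi'(S)+o_{\mathbb P}(1).$$

Taking sines and cosines, we find that $\chi(t)=\mathbb E_\mu e^{\mathrm itS}$ satisfies
$$\chi'(t)=\big(\mathrm i\,\mathbb E_\mu S-t\operatorname{Var}_\mu S\big)\chi(t)+o_{\mathbb P}(1).$$
The error has bounded second moment, locally uniformly in $t$, so its absolute value has integral tending to zero in probability on compact intervals. Solving the differential equation proves the proposition. ∎

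### A.3 Held-out edges

Call an edge of $A$ *held out* if its entry was selected for replacement in forming $A^s$. Given $(\tau,A^s)$, the pairs are held-out edges independently. The probability is $(1-s)B_{\tau_i\tau_j}/n+O(n^{-2})$ on non-edges of $A^s$, and $O(1/n)$ on its edges.

For an estimated labeling $\widehat\tau$, let $N_{ky}=n^{-1}\#\{i:\tau_i=k,\widehat\tau_i=y\}$ be its confusion matrix.

**Lemma A.4.** For $\vartheta\in\Omega$, there are $c>0$ and a randomized estimator $\widehat\tau$, which may depend on $\vartheta$, such that the least singular value of $N$ is at least $c$ with probability tending to one.

*Proof.* In the general model, take $\widehat\tau_i=1+\min(d_i,K-1)$. Then $N$ converges in probability. Up to invertible row and column operations, its limit is the matrix of the functions $1,t,\dots,t^{K-2},e^t$ at the $K$ distinct expected degrees. This matrix is invertible by Rolle's theorem.

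In the planted partition model, choose $s<1$ with $\vartheta^s\in\Omega$, and let $x(A^s)$ achieve weak recovery. For any small $\varepsilon>0$, there are deterministic vectors $\beta_n\perp\mathbf 1$, with norms bounded below independently of $\varepsilon$, such that $\|\beta(x(A^s))-\beta_n\|\le\varepsilon$ has probability bounded below. By symmetry, the same holds for each coordinate permutation of $\beta_n$. These permutations span $\mathbf 1^\perp$, uniformly in $n$ by compactness.

For each of these finitely many events, consider the least number of label and edge changes that bring $(\tau,A^s)$ into it. This number has variance $O(n)$ by the Efron–Stein inequality. It vanishes with probability bounded below, so it is $O_{\mathbb P}(\sqrt n)$.

Form the list of all $x(A')$ with $A'$ within $n^{2/3}$ edge changes of $A^s$. It has size $e^{o(n)}$. With probability tending to one, it contains $K-1$ members whose vectors $\beta$ have Gram determinant bounded below.

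Let $A^{\rm out}$ be the adjacency matrix of the held-out edges, and let $\bar x$ be the mean of $x$. By Bernstein's inequality, uniformly over pairs in the list,
$$\frac{x^\top A^{\rm out}x'}{(1-s)n}=(a-b)\,\beta(x)^\top\beta(x')+\frac{a+(K-1)b}K\,\bar x\,\bar x'+o_{\mathbb P}(1).$$
Since $a\ne b$, we can select such members $x^1,\dots,x^{K-1}$ from the data. Independently for each $i$, set $\widehat\tau_i=y$ with probability $x_i^y/K$ for $y<K$, and $\widehat\tau_i=K$ otherwise. This estimator has the required property. ∎

Now fix $\vartheta,\vartheta^s\in\Omega$ with $s<1$. Compute $\widehat\tau$ from $A^s$ by Lemma A.4. Let $\mathcal C$ be the compact set of nonnegative matrices with total sum one and least singular value at least the constant in that lemma.

Assign each held-out edge to a *calibration graph* with probability $1/2$. Let $M(N,B)$ be the collection
$$M_1=N^\top\mathbf 1,\qquad M_2=N^\top BN,\qquad M_{3,y}=N^\top B\operatorname{diag}(N_{\cdot y})BN\quad(y\in[K]).$$
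Estimate it by $\widehat M$, the counts of nodes, ordered edges and ordered two-edge paths in the calibration graph, classified by $\widehat\tau$. A count involving $j$ edges is divided by $n((1-s)/2)^j$. The identification below is the usual three-way argument for latent classes (see Allman, Matias and Rhodes, 2009).

**Lemma A.5.**

1. Under $\vartheta'=(\pi',B')$, all moments of $\sqrt n(\widehat M-M(N,B'))$ and $\sqrt n(N\mathbf 1-\pi')$ are bounded, uniformly in $n$ and $\vartheta'\in\mathcal K$.
2. For $N_0\in\mathcal C$, $\vartheta'\in\mathcal K$ and any confusion matrix $N$, some relabeling of the blocks satisfies
$$\|(N,B')-(N_0,B)\|\le C\,\|M(N,B')-M(N_0,B)\|.$$

*Proof.* Given $(\tau,A^s,\widehat\tau)$, the calibration edges are independent with probabilities $O(1/n)$. The counts therefore have central moments of order $2j$ bounded by $C_jn^j$. Their conditional means differ from the stated values, before normalization, by $O(1+|E(A^s)|/n)$. This and multinomial moment bounds prove part 1.

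For part 2, we may assume that the right side is small. Then $M_2$ shows that $N$ and $B'$ have bounded inverses. Put $P=\operatorname{diag}(N\mathbf 1)^{-1}N$. We have
$$\Big(\sum_{y'}M_{3,y'}\Big)^{-1}M_{3,y}=(B'N)^{-1}\operatorname{diag}(P_{\cdot y})(B'N).$$
The joint eigenvalues of these matrices are the rows of $P$, which are distinct. A generic linear combination has simple eigenvalues, so $P$ is locally a smooth function of $M$, up to the order of its rows. Then $M_1=P^\top N\mathbf 1$ determines $N$, and $M_2$ determines $B'$. Compactness of $\mathcal C$ gives a uniform Lipschitz constant. ∎

Let $\widehat N$ attain
$$\mathcal D_n=\min_{N_0\in\mathcal C}\big\{\|\widehat M-M(N_0,B)\|+\|N_0\mathbf 1-\pi\|\big\}.$$
Under $\vartheta$ and its local alternatives, $\mathcal D_n=O_{\mathbb P}(n^{-1/2})$.

*Proof of Theorem 3.1.* The event $\mathcal A=\{\mathcal D_n\le R/\sqrt n\}$ has $\mathbb P_\vartheta$-probability close to one when $R$ is large. Suppose that $\vartheta'\in\mathcal K$ is at distance $j/\sqrt n$ from the relabelings of $\vartheta$, with $j\ge CR$. Lemma A.5 gives $\mathbb P_{\vartheta'}(\mathcal A)\le C_rj^{-2r}$ for every $r$.

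Cover $\mathcal K$ by a grid of cubes of side $n^{-1/2}$, and choose $\vartheta'\in\mathcal K$ in each. The complete log-likelihood is concave. On such a cube, it therefore exceeds its value at $\vartheta'$ by at most $C$ times the norm of the normalized score at $\vartheta'$, which has bounded exponential moments. A change of measure and Cauchy–Schwarz give
$$\mathbb E_\vartheta\Big[\mathbb I_{\mathcal A}\sup_{\text{cube}\,\cap\,\mathcal K}e^{\ell_n(\cdot)-\ell_n(\vartheta)}\Big]\le C\,\mathbb P_{\vartheta'}(\mathcal A)^{1/2}\le C_r'j^{-r}.$$
Take $r$ larger than the dimension. The sum over cubes with $j\ge R'$ tends to zero as $R'\to\infty$, uniformly in $n$. The likelihood ratio at $\widehat\vartheta$ is at least one, so Markov's inequality finishes the proof. ∎

**Lemma A.6 (Simulating a survey).** Let $\vartheta,\vartheta^s\in\Omega$ with $s<1$. There are $\delta>0$ and randomized maps $A\mapsto(A^s,Y')$, not depending on $h$, with the following property. For each fixed $h$, under $\vartheta+h/\sqrt n$, the law of $(A^s,Y')$ is within $o(1)$ in total variation of the law of $A^s$ together with a survey.

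*Proof.* By Lemma A.5, $\widehat N=N+O_{\mathbb P}(n^{-1/2})$ up to a relabeling that fixes $\vartheta$. In the general model this relabeling is the identity. Assume for now that it is.

Give each remaining held-out edge a uniform orientation and a uniform slot in $\{1,\dots,40\}$. Draw $T$ and the nodes $i_t$ as in a survey. With probability $1-O(n(T_n/n)^{41})=1-o(1)$, no node is drawn more than 40 times. At the $j$th draw of node $i$, read $\widehat\tau$ at a uniform out-neighbor in slot $j$, or read $0$ if there is none.

Condition on $\tau$, $A^s$, $\widehat\tau$ and the calibration graph. The arcs examined can be replaced by independent Poisson arcs of intensity $(1-s)B_{\tau_i\tau_j}/(160n)$, at a total variation cost $O_{\mathbb P}(T_n/n)$. Indeed, $O(nT_n)$ pairs cost $O(n^{-2})$ each, and the $O_{\mathbb P}(T_n)$ pairs that already carry an edge cost $O(1/n)$ each.

The readings are then independent, with laws $F(\tau_i,\cdot)$. The matrix $F$ is a smooth function of $N$ and the true connectivity matrix. Its columns $1,\dots,K$ form a positive diagonal matrix times the product of these two invertible matrices.

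Let $\widehat F$ be its value at $(\widehat N,B)$. Then $\widehat F=F+O_{\mathbb P}(n^{-1/2})$, and $\widehat F$ has a uniformly bounded right inverse $\widehat F^+$. For small fixed $\delta$,
$$\Gamma=K^{-1}\mathbf 1\mathbf 1^\top+\delta\,\widehat F^+\big(\mathrm{Id}-K^{-1}\mathbf 1\mathbf 1^\top\big)$$
is a $(K+1)\times K$ stochastic matrix with $\widehat F\Gamma=W$. Pass each reading through $\Gamma$. The resulting channel is $W+O_{\mathbb P}(n^{-1/2})$. Since $W$ is positive, the squared Hellinger distance from a survey is $O_{\mathbb P}(T_n/n)=o_{\mathbb P}(1)$.

In the planted partition model, this produces a survey of a permutation of the labels. Apply a further independent uniform permutation to the symbols. The combined permutation is then independent of $(\tau,A^s)$. The law of that pair is invariant under relabeling, so the output has the required law. ∎

### A.4 Removing the survey

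Fix a segment $\{\vartheta^s:s_0\le s\le1\}\subset\Omega$. Let $L^s(h)$ be the likelihood ratio of $A^s$ when the original parameter is $\vartheta+h/\sqrt n$ rather than $\vartheta$. Let $i_n(s,h)$ be the corresponding Fisher information per node in direction $h$, and put $a_n(s,h)=\mathbb E\sqrt{L^s(h)}$.

For $s<s'$, the graph $A^s$ can be generated from $A^{s'}$ without knowing the parameter. Thus $a_n$ is nonincreasing and $i_n$ is nondecreasing in $s$, and both are bounded. By Helly's theorem, any subsequence has a further subsequence along which they converge for all $s$ and all rational $h$. Work along it. Call $s\in(s_0,1)$ *regular* if all the limits $a(\cdot,h)$ and $i(\cdot,h)$ are continuous at $s$. All but countably many $s$ are regular.

**Lemma A.7.** At a regular $s$, the complete score for $\vartheta^s$ is conditionally normal given $A^s$.

*Proof.* Take $s'>s$, and apply Lemma A.6 to $\vartheta^{s'}$ with retention probability $s/s'$. Let $\widetilde L$ be the likelihood ratio of $A^s$ together with the resulting survey, and write $L=L^s=\mathbb E[\widetilde L\mid A^s]$. Hellinger affinity cannot decrease under a randomized map, so
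$$\mathbb E\sqrt{\widetilde L(h)}\ge a_n(s',h)-o(1).$$
It follows that
$$\mathbb E\,\frac{(\sqrt{\widetilde L}-\sqrt L)^2}{2\sqrt L}=\mathbb E\sqrt L-\mathbb E\sqrt{\widetilde L}\le a(s,h)-a(s',h)+o(1).$$
By contiguity, $\log L$ is tight. Hence $\log\widetilde L(h)-\log L(h)$ tends to zero in probability as $n\to\infty$ and then $s'\downarrow s$. For each fixed $s'$, Proposition A.2 and (3) show that $\log\widetilde L$ is asymptotically quadratic. The converse part of Lemma A.1 now applies. ∎

### A.5 The information is deterministic

Fix a rational $h$. At a regular $s$, (3) reads
$$\log L^s(th)=t\Delta^s-\tfrac12t^2J^s+o_{\mathbb P}(1).$$
Here $\Delta^s$ and $J^s$ are functions of $A^s$ with bounded second moments. The law of total variance gives $\mathbb EJ^s\to i(s,h)$.

We use the following consequence of reverse hypercontractivity (Mossel, Oleszkiewicz and Sen, 2013).

> Let $(X_e,Y_e)$ be independent pairs of finite-valued variables with $\mathbb P(Y_e=y\mid X_e=x)\ge\alpha\,\mathbb P(Y_e=y)$ for all $e,x,y$, where $\alpha>0$. If an event determined by $X$ and an event determined by $Y$ each have probability at least $\varepsilon$, then their intersection has probability at least $c(\alpha,\varepsilon)>0$, whatever the number of pairs.

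**Lemma A.8.** At a regular $s$, $J^s-\mathbb EJ^s\to0$ in probability.

*Proof.* *Step 1: monotonicity.* Take a regular $s'>s$, and generate $A^s$ from $A^{s'}$. Then $L^s=\mathbb E[L^{s'}\mid A^s]$. By Markov's inequality, for fixed $t>0$,
$$t(\Delta^{s'}-\Delta^s)-\tfrac12t^2(J^{s'}-J^s)\le t+o_{\mathbb P}(1)$$
outside an event of probability at most $e^{-t}$. Divide by $t^2$ and let $t$ be large. Tightness gives
$$J^{s'}\ge J^s-o_{\mathbb P}(1).\tag{15}$$

*Step 2: concentration given the labels.* Let $J^*$ be computed from a copy of $A^{s'}$ that is independent of $A^s$ given $\tau$. We claim that $J^*\ge J^s-o_{\mathbb P}(1)$.

Otherwise, by tightness, there are $x$ and $\varepsilon>0$ such that, along a subsequence and for a set of $\tau$ of probability at least $\varepsilon$,
$$\mathbb P(J^s>x+\varepsilon\mid\tau)\ge\varepsilon\quad\text{and}\quad\mathbb P(J^{s'}<x\mid\tau)\ge\varepsilon.$$
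Given $\tau$, the pairs $(A^{s'}_{ij},A^s_{ij})$ satisfy the hypothesis of the quoted result, because each entry is replaced by a Bernoulli$(1/n)$ variable with probability $1-s/s'$. The two events then occur together with probability bounded below, contradicting (15).

The claim gives $\mathbb E|J^*-J^s|\le i(s',h)-i(s,h)+o(1)$. Letting $s'\downarrow s$ shows that $J^s-\mathbb E[J^s\mid\tau]\to0$ in probability. By exchangeability, $\mathbb E[J^s\mid\tau]=j_n(X)$ depends only on the vector $X$ of block sizes.

*Step 3: the block sizes.* Write $(\pi,B)$ for $\vartheta^s$. Resample the labels of the isolated nodes from their conditional law given $A^s$ and the other labels. Let $X'$ be the new block sizes. The joint law of graph and labels is unchanged, so $J^s-j_n(X')\to0$ in probability.

Let $\mathcal X_R$ be the set of size vectors within $R\sqrt n$ of $n\pi$. Outside an event whose limiting probability vanishes as $R\to\infty$, the following hold:

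* $X\in\mathcal X_R$;
* $X'$ has conditional probability at least $1/2$ of lying in $\mathcal X_R$;
* the number $z_k$ of isolated nodes with label $k$ is $n\pi_ke^{-(B\pi)_k}+O(R\sqrt n)$.

Within this range, moving one isolated node from block $l$ to block $k$ multiplies the conditional probability of the size vector by
$$\frac{z_l}{z_k+1}\cdot\frac{\pi_ke^{-(B\pi)_k}}{\pi_le^{-(B\pi)_l}}\big(1+O(R/\sqrt n)\big)=1+O(R/\sqrt n).$$
So every point of $\mathcal X_R$ has conditional probability at least $c_R/|\mathcal X_R|$. It follows that $J^s$ is within $o_{\mathbb P}(1)$ of $j_n$ on all but an $o_{\mathbb P}(1)$ fraction of $\mathcal X_R$. Hence it is within $o_{\mathbb P}(1)$ of a median of $j_n$ over $\mathcal X_R$, which is deterministic. Let $R\to\infty$ and use uniform integrability. ∎

### A.6 Proofs of the limit theorems

*Proof of Theorem 3.2.* At a regular point of a segment, Lemmas A.7 and A.8 show that $S_n$ is conditionally normal with asymptotically deterministic covariance. By the law of total variance, that covariance is $I_{\rm c}-I_n+o_{\mathbb P}(1)$. Comparing characteristic functions with the unconditional limit of $S_n$ gives $\Delta_n\approx\mathcal N(0,I_n)$. This proves part 1 at such points, and Lemma A.1 gives part 3.

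Let $\epsilon_n(\vartheta)\in[0,1]$ be the expected bounded Lipschitz distance, truncated at one, between the conditional law of $S_n$ and $\mathcal N(\Delta_n,\operatorname{Cov}S_n-I_n)$. The preceding subsequence argument shows that
$$\int_{s_0}^1\epsilon_n(\vartheta^s)\,ds\to0$$
on every segment in $\Omega$. Integrate over $\vartheta$ in a small ball, with $s_0$ close to one. The maps $\vartheta\mapsto\vartheta^s$ are affine and close to the identity, so the integral of $\epsilon_n$ over a smaller concentric ball tends to zero. This proves parts 1 and 3 for almost all $\vartheta$.

For part 2, we have $I_n\preceq I_{\rm c}+o(1)$. Suppose that a subsequential limit of $I_n$ had a null vector $h\ne0$. By part 3, the laws of $A$ under $\vartheta$ and $\vartheta+th/\sqrt n$ would approach each other in total variation for every fixed $t$. For large $t$, the event $\mathcal A$ in the proof of Theorem 3.1 separates them, a contradiction. ∎

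*Proof of Theorem 3.3.* Theorems 3.1 and 3.2 give
$$\sqrt n(\widehat\vartheta-\vartheta)=I_n^{-1}\Delta_n+o_{\mathbb P}(1),\qquad\widehat I=I_n+o_{\mathbb P}(1).$$
The first two limits, the chi-squared limit and efficiency are standard consequences of this expansion and local asymptotic normality (Le Cam and Yang, 2000).

Up to $O_{\mathbb P}(1/n)$, $Q_{\rm O}$ equals $Q$ evaluated at the complete-data maximum likelihood estimator. In the planted partition model this uses the fact that imbalances in block sizes and volumes enter only quadratically. Hence
$$\sqrt n\,(Q_{\rm ML}-Q_{\rm O})=q^\top\big(I_n^{-1}\Delta_n-I_{\rm c}^{-1}S_n\big)+o_{\mathbb P}(1).$$
By Theorem 3.2, $(\Delta_n,S_n)$ is asymptotically jointly normal, with covariances $I_n$ and $I_{\rm c}$ and cross-covariance $I_n$. The variance of the right side is therefore $q^\top(I_n^{-1}-I_{\rm c}^{-1})q+o(1)$. ∎

*Proof of Corollary 3.4.* Every subsequence has a further subsequence along which all but countably many $s$ are regular. At each such $s$, the preceding proofs apply to $\vartheta^s$. The map $\vartheta\mapsto\vartheta^s$ is affine and invertible, so the studentized statistic converges in law to $\mathcal N(0,1)$ for that $s$. Averaging over $s$ by dominated convergence completes the proof. ∎
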